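\documentclass[leqno]{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Osh}{\mathcal{O}^{\mathrm{sh}}_{\ZZ}}
\newcommand{\Aw}{\mathcal{A}_{w_0}}
\newcommand{\At}{\mathcal{A}_{t,w_0}}
\newcommand{\Aup}{\mathcal{A}^{\mathrm{up}}_{t,w_0}}
\newcommand{\cqt}{\chi_{q,t}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\That}{\widehat{\mathcal{T}}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Canonical bases and $(q,t)$-characters\\ for shifted quantum affine algebras}
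\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a $(q,t)$-character to every simple object of the category $\Osh$ of representations of shifted quantum affine algebras, in all finite types. These series have positive coefficients, are computed by a Kazhdan--Lusztig algorithm, and specialize to the $q$-characters at $t=1$. They form a basis, with positive structure constants, of the upper quantum cluster algebra attached to the Geiss--Hernandez--Leclerc quiver, and this basis contains all quantum cluster monomials. As applications we prove two conjectures: that of Geiss--Hernandez--Leclerc, that every cluster monomial is the class of a simple module, and that of Hernandez on the $(q,t)$-characters of finite-dimensional modules, which was open in types $F_4$ and $G_2$.
\end{abstract}

\tableofcontents

\section*{Introduction}

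Let $\g$ be a complex simple Lie algebra of any finite type. The shifted quantum affine algebras of Finkelberg and Tsymbaliuk \cite{FT} have a category $\mathcal O^{\mathrm{sh}}$ of representations, due to Hernandez \cite{H23}, whose Grothendieck group is a ring. Up to a constant twist, the simple objects of its integral part $\Osh$ are modules $L(g)$ indexed by the finitely supported integer vectors $g\in\ZZ^{(V)}$, where $V$ is the vertex set of an infinite quiver. In general they are infinite-dimensional.

Geiss, Hernandez and Leclerc found a dense cluster algebra $\Aw$ in $K_0(\Osh)$, first in simply-laced types \cite{GHL1} and then in all types \cite{GHL2}. They conjectured that every cluster monomial is the class of a simple object. This is known for $\mathfrak{sl}_2$ and for the cluster monomials coming from finite-dimensional modules \cite{GHL1}, and for the $Q$-variables in simply-laced types \cite{KLLPW}. The general case is recorded as open in \cite{GHL2}.

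In simply-laced types, Paganelli \cite{P1} constructed a quantization $\At$ of $\Aw$ and defined the quantum Grothendieck ring of $\Osh$ as its completion. She showed that this ring contains Bittmann's ring for the Borel subalgebra \cite{Bit}. See also \cite{P2}, and \cite{Qinf} for another quantization. The construction does not assign a quantum class to an arbitrary simple module, and the problem of defining $(q,t)$-characters is raised in \cite[Section 7.3]{P1}.

In this paper we solve that problem for every $\g$. In Definition \ref{def:qt} we introduce bar-invariant series $\cqt(g)$, with coefficients in $\NN[t^{\pm1/2}]$, in a completed quantum torus. Our first main result, Theorem \ref{thm:A}, is that
\[
\cqt(g)|_{t=1}=\chi_q(L(g))\qquad\text{for all }g\in\ZZ^{(V)}.
\]
We then define $\At$ in all types by Paganelli's formula, and let $\Aup$ be the corresponding upper quantum cluster algebra. Our second main result, Theorem \ref{thm:B}, is an isomorphism of algebras
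\[
\Aup\;\simeq\;\bigoplus_{g\in\ZZ^{(V)}}\ZZ[t^{\pm1/2}]\,\cqt(g).
\]
No completion is taken here. The structure constants are positive, and every quantum cluster monomial is one of the $\cqt(g)$. Thus $\Aup$ deforms the Grothendieck ring of finite length modules together with its basis of simple classes. The basis is computed from the prefundamental representations by a Kazhdan--Lusztig algorithm (Corollary \ref{cor:KL}).

The first application is the conjecture of Geiss--Hernandez--Leclerc, in all types (Theorem \ref{thm:GHL}). The second is Hernandez's conjecture \cite{H04} that the canonical basis of the quantum Grothendieck ring of finite-dimensional modules specializes to the simple classes (Theorem \ref{thm:Her}). This was known in types $ADE$ \cite{Nak}, in type $B$ \cite{FHOO1}, in type $C$ \cite{FQ}, and for reachable modules \cite{FHOO2}. Negu\c{t} \cite{N26} recently gave a uniform approach conditional on a purity conjecture. Our proof is uniform and unconditional.

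The method draws on several earlier works. On the cluster side we rely on Qin's common triangular bases and freezing operators \cite{Q17,Q20,Q24}; freezing was applied to $(q,t)$-characters in \cite{FQ}. On the representation side we let the difference operators of \cite{GKLO,FT} act on modules over a quiver Hecke algebra. This idea comes from Kamnitzer--Tingley--Webster--Weekes--Yacobi \cite{KTWWY}. It was extended to non-symmetric types by Varagnolo--Vasserot \cite{VV25}, and the resulting characters were related to Bott--Samelson varieties in \cite{KLLPW}. We prove directly the case that we need. What connects the two sides is a framing of a finite piece of the basic quiver, which turns it into the quiver of a unipotent cell in a symmetric Kac--Moody group. The Chamber Ansatz then identifies the triangular basis with characters of simple modules over the quiver Hecke algebra.

Sections \ref{s:shifted} and \ref{s:words} collect the background. Section \ref{s:qt} proves Theorem \ref{thm:A}, and Section \ref{s:ring} proves Theorem \ref{thm:B}. The applications are in Sections \ref{s:GHL} and \ref{s:Her}. Section \ref{s:further} states what remains open, in particular the equality $\At=\Aup$, which we neither prove nor use.

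\section{Background: shifted quantum affine algebras}\label{s:shifted}

Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, with minimal symmetrizer $(d_i)$. Put $b_{ij}=d_ic_{ij}$ and $d=\max d_i$. Fix $q\in\CC^*$, not a root of unity, and a logarithm of $q$. Put $q_i=q^{d_i}$. The set $\NN$ contains $0$.

A shifted quantum affine algebra is generated by the coefficients of series $x_i^\pm(w)=\sum_{m\in\ZZ}x^\pm_{i,m}w^m$ and $\phi_i^\pm(z)=\sum_m\phi^\pm_{i,m}z^m$. Here $\phi_i^\pm(z)$ is a Laurent series in $z^{\pm1}$ with invertible leading coefficient. The $\phi^\pm_{i,m}$ commute, and the only other relations we shall use are
\begin{align}
\phi_i^{\epsilon}(z)\,x_j^{\pm}(w)&=\frac{q^{\pm b_{ij}}w-z}{w-q^{\pm b_{ij}}z}\;x_j^{\pm}(w)\,\phi_i^{\epsilon}(z),\label{R1}\\
[x^+_{i,m},x^-_{j,n}]&=\delta_{ij}\,\frac{\phi^+_{i,m+n}-\phi^-_{i,m+n}}{q_i-q_i^{-1}}.\label{R2}
\end{align}
An $\ell$-weight is an $I$-tuple $\Psi$ of rational functions of $z$, regular and non-zero at $0$. Each $\Psi$ is the highest $\ell$-weight of a simple module $L(\Psi)$ with finite-dimensional weight spaces. The $q$-character $\chi_q$ records the dimensions of the generalized eigenspaces of the $\phi_i^\pm(z)$, and it is an injective ring morphism on $K_0(\mathcal O^{\mathrm{sh}})$ \cite{H23}.

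Write $\langle a\rangle=a^{-1/2}(1-az)$. Let $A_{j,a}$ be the $\ell$-weight with components
\[
A^{(i)}_{j,a}(z)=q^{b_{ij}}\frac{1-q^{-b_{ij}}az}{1-q^{b_{ij}}az}.
\]
Let $V$ be one of the two connected components of the quiver on $I\times\ZZ$ with arrows $(i,r)\to(j,r+b_{ij})$ for $b_{ij}\ne0$. For $v=(i,r)\in V$, let $\Psi_v$ have $i$-th component $\langle q^r\rangle$ and all other components $1$. For $g\in\ZZ^{(V)}$ put $\Psi^g=\prod_v\Psi_v^{g_v}$ and $L(g)=L(\Psi^g)$. The simple objects of $\Osh$ are the twists of the $L(g)$ by constant $\ell$-weights. The exchange matrix $B$ of the quiver is given by
\[
Be_{(i,r)}=\sum_{j:\,b_{ij}\neq0}\big(e_{(j,r+b_{ij})}-e_{(j,r-b_{ij})}\big),\qquad\text{so that}\qquad\Psi^{Be_{(i,r)}}=A_{i,q^r}^{-1}.
\]

\begin{lemma}\label{lem:recognition}
Let $\mathbf M$ be a vector space with operators $x^\pm_{i,m}$ and commuting operators $\phi^\pm_{i,m}$ satisfying \eqref{R1} and \eqref{R2}. Suppose that $\mathbf M$ is generated under the $x^-_{i,m}$ by a vector $\xi$ of highest $\ell$-weight $\Psi$, and that only the multiples of $\xi$ are killed by all $x^+_{i,m}$. Then $\mathbf M\simeq L(\Psi)$.
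\end{lemma}

\begin{proof}
Let $P$ be a homogeneous polynomial in the $x^-_{i,m}$. In both spaces, $P\xi=0$ if and only if $QP\xi=0$ for all words $Q$ in the $x^+_{i,m}$ of the opposite weight. The scalars $QP\xi/\xi$, and the action of all operators on $P\xi$, are determined by \eqref{R1}, \eqref{R2} and $\Psi$.
\end{proof}

The next lemma says that $q$-characters are local. It can also be read from Negu\c{t}'s residue description of the $\ell$-weight spaces, recalled in \cite[Theorem 2.10]{N26}. For $n\in\NN^{(I\times\CC^*)}$ put $A^{-n}=\prod A_{j,a}^{-n_{j,a}}$.

\begin{lemma}\label{lem:local}
Every $\ell$-weight of $L(\Psi)$ has the form $\Psi A^{-n}$. Its multiplicity does not change if the $i$-th component of $\Psi$ is multiplied by a non-zero constant, or by $(1-bz)^{\pm1}$ with $n_{i,b}=0$.
\end{lemma}

\begin{proof}
We first recall a standard argument, as in \cite{MY}. Let $\xi_m$ be the component of $x^\pm_{j,m}$ between two fixed $\ell$-weight spaces. By \eqref{R1}, the shift $\xi_m\mapsto\xi_{m+1}$ is the commutator with a multiple of $(\phi^+_{j,0})^{-1}\phi^+_{j,1}$, and this commutator has a single eigenvalue $a$. So the sequence $(\xi_m)$ is killed by a power of $(\mathrm{shift}-a)$. If it is non-zero, \eqref{R1} shows that the two $\ell$-weights differ by $A_{j,a}^{\pm1}$. The first assertion follows.

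Constants are absorbed by rescaling $\phi_i^\pm$ and $x_i^+$. Next, twist $L(\Psi)$ by the shift homomorphism
\[
\phi^\pm_i(z)\mapsto(1-bz)\phi_i^\pm(z),\qquad x^+_{i,m}\mapsto x^+_{i,m}-b\,x^+_{i,m-1},
\]
which fixes the other generators. The result is again a highest $\ell$-weight module, with the same $\ell$-weight spaces. Let $\mathbf N=\bigoplus_n\mathbf N_n$ be its maximal proper submodule. We must show that $\mathbf N_n=0$ whenever $n_{i,b}=0$.

If not, take a minimal such $n$ with $\mathbf N_n\neq0$. Then $n\neq0$, and any $\xi\in\mathbf N_n$ is killed by all the twisted raising operators. So each component of $(x^+_{i,m}\xi)_m$ is killed by $(\mathrm{shift}-b)$. It is also killed by a power of $(\mathrm{shift}-a)$ for some $a$ with $n_{i,a}>0$, and $a\neq b$. Hence $\xi$ is killed by all the original raising operators. This contradicts the simplicity of $L(\Psi)$.
\end{proof}

\section{Background: words, triangular bases and quiver Hecke algebras}\label{s:words}

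\subsection{Signed words}

Let $\mathsf I$ be a finite graph without loops or multiple edges. A \emph{signed word} is a finite or bi-infinite sequence of letters, written from top to bottom on a vertical line. Each letter $k$ has a colour in $\mathsf I$ and a sign $\epsilon_k=\pm1$. The letters of one colour cut the line into intervals, the \emph{chambers} of that colour. Bounded chambers are mutable and the others are frozen. In a bi-infinite word we assume that all chambers are bounded.

Let $k^\uparrow$ and $k^\downarrow$ be the chambers just above and just below $k$, of the same colour as $k$. Let $N(k)$ be the set of chambers of adjacent colours which contain $k$. Put
\[
\lambda_k=e_{k^\uparrow}+e_{k^\downarrow}-\sum_{u\in N(k)}e_u,\qquad\delta_k=e_{k^\uparrow}-e_{k^\downarrow}.
\]
The exchange matrix of the word is defined, for mutable $v$, by
\[
Be_v=\frac12\sum_k\epsilon_k\big((\lambda_k\cdot e_v)\,\delta_k-(\delta_k\cdot e_v)\,\lambda_k\big).
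\]
These are the quivers of double Bott--Samelson cells \cite{SW}. Let $v$ have top letter $k$ and bottom letter $k'$. The following facts are standard and follow from the formula.
\begin{itemize}
\item[(W1)] If all letters are positive, then $Be_v=\lambda_k-\lambda_{k'}$.
\item[(W2)] Exchanging two consecutive letters of opposite signs does not change $B$ if their colours differ. If their colours agree, it is the mutation at the chamber between them.
\item[(W3)] The chamber $k'^{\downarrow}$ occurs in $Be_v$ with coefficient $\pm1$. Every other chamber that occurs begins above $k'$.
\end{itemize}

\subsection{The basic word and the quantum torus}

The \emph{basic word} of $\g$ has a positive letter $(j,r)$ whenever $(j,r\pm d_j)\in V$. The letters are ordered by decreasing $r$, and ties are broken by a fixed order on $I$. The letter $(j,r)$ has \emph{type} $j$ and colour $(j,r\bmod 2d_j)$. We label by $(j,r)\in V$ the chamber between the letters $(j,r+d_j)$ and $(j,r-d_j)$. For $c_{ji}<0$ put
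\[
E_{ji}=\{d_j(c_{ji}+1),\ d_j(c_{ji}+3),\ \dots,\ -d_j(c_{ji}+1)\}.
\]
We join the colour of the letter $(j,r)$ to the colours of the chambers $(i,r+p)$ for $p\in E_{ji}$. Since $|p|<d_i$, these chambers contain the letter, so
\begin{equation}\label{eq:N}
N\big((j,r)\big)=\{(i,r+p)\mid c_{ji}<0,\ p\in E_{ji}\}.
\end{equation}
By (W1), the exchange matrix of the basic word is the matrix $B$ of Section \ref{s:shifted}. The graph of colours is the Dynkin diagram of $\g$ in simply-laced types. It has type $A_{2n-1},D_{n+1},E_6,D_4$ when $\g$ has type $B_n,C_n,F_4,G_2$. This is the unfolding of \cite{FO}.

\begin{example}
In type $G_2$, call $0$ the central vertex of $D_4$ and $1,2,3$ its leaves. The sequence of colours is periodic, with period $0,1,0,2,0,3$.\hfill$\diamondsuit$
\end{example}

The symmetric matrix $(z^{b_{ij}}-z^{-b_{ij}})_{i,j}$ is invertible over $\ZZ((z))$. Write its inverse as $\sum_m\beta(m)z^m$, and define a skew-symmetric form on $\ZZ^{(V)}$ by
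\[
\Lambda(e_{(i,r)},e_{(j,s)})=\beta_{ij}(s-r)-\beta_{ij}(r-s).
\]
Multiplying the matrix by its inverse gives
\begin{equation}\label{eq:compat}
\Lambda(Be_v,e_u)=2\delta_{uv}.
\end{equation}
In simply-laced types $\Lambda$ is the matrix $\Lambda_e$ of \cite{Bit,P1}, and $B=-B_e$.

For any quantum seed \cite{BZ} we normalize the form as in \eqref{eq:compat}. Its torus has a $\ZZ[t^{\pm1/2}]$-basis $X^p$, with $X^p*X^{p'}=t^{\Lambda(p,p')/2}X^{p+p'}$. The bar involution inverts $t^{1/2}$ and fixes each $X^p$. We write $p'\preceq p$ if $p'=p+Bn$ with $n\geq0$. Since $B$ is injective, the intervals of this order are finite. A series is \emph{pointed of degree $p$} if it has the form $X^p+\sum_{p'\prec p}\kappa_{p'}X^{p'}$. Cluster monomials are pointed, and their degrees are their $g$-vectors.

For the basic word we write $\Psi^p$ in place of $X^p$. We let $\That$ be the algebra of formal sums whose exponents lie in a finite union of sets $g+B\NN^{(V)}$.

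\subsection{Triangular bases}

\begin{theorem}[Qin]\label{thm:Qin}
Consider a quantum seed with a finite set $S$ of mutable vertices and invertible frozen variables. Suppose that the quiver on $S$ is a full subquiver of the mutable part of the quiver of a finite signed word. Then the upper quantum cluster algebra has a basis $\{\sL^S_p\}$, the common triangular basis, indexed by all exponents $p$, with the following properties.
\begin{itemize}
\item[(T1)] $\sL_p^S=\sum_{n\in\NN^S}c_n(p)X^{p+Bn}$ with $c_0(p)=1$. The $c_n(p)$ are bar-invariant elements of $\NN[t^{\pm1/2}]$, and depend only on the quiver on $S$ and on $p|_S$.
\item[(T2)] The basis is the same for all seeds of the mutation class. It contains the quantum cluster monomials, and its structure constants lie in $\NN[t^{\pm1/2}]$. Mutation at a vertex $v$ with $p_v=0$ does not change the degree of $\sL^S_p$.
\item[(T3)] If $a|_S\ge0$, then $\sL^S_a=X^a$ and
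\[
t^{-\Lambda(a,p)/2}X^a*\sL^S_p\in\sL^S_{a+p}+\sum_{p'\prec a+p}t^{-1/2}\NN[t^{-1/2}]\,\sL^S_{p'}.
\]
\item[(T4)] Freezing the vertices outside $S'\subset S$ does not change $c_n(p)$ for $n\in\NN^{S'}$.
\item[(T5)] Each $\sL^S_p$ has a smallest exponent for $\preceq$, and this exponent determines $p$.
\end{itemize}
\end{theorem}

The notion is defined in \cite{Q17}. Existence, positivity, change of coefficients and freezing are in \cite{Q20,Q24}. Property (T5) is the existence of codegrees, see \cite[Section 3]{Qtrop}.

Now take a bi-infinite signed word with a form satisfying \eqref{eq:compat}. By (T4), for each finitely supported $p$ there is a formal series
\[
\sL_p=\sum_{n\geq0}c_n(p)X^{p+Bn}
\]
whose truncation to any finite set $S$ is $\sL_p^S$. The following proposition is close to results of \cite{Qinf}.

\begin{proposition}\label{prop:infinite}
The series $\sL_p$ which are Laurent polynomials form a basis $\mathbf L$ of the upper quantum cluster algebra. It satisfies \textup{(T2)} and \textup{(T3)}.
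\end{proposition}

\begin{proof}
The set $\mathbf L$ consists of the elements which belong to $\{\sL_p^S\}$ for all large $S$. So it lies in the upper quantum cluster algebra, and it inherits (T2) and (T3) once we know that it spans.

Let $u$ be in the upper quantum cluster algebra. Let $Z$ be the finite set of exponents lying between two exponents of $u$. For a finite set $S$, expand $u$ in the basis $\{\sL_p^S\}$. Among the basis elements that occur, a maximal degree is an exponent of $u$. By (T5), so is a minimal element among their smallest exponents. Hence all exponents of all these basis elements lie in $Z$.

For $S$ large, each $p\in Z$ satisfies one of two conditions: either $\sL^S_p=\sL_p$, or $\sL^S_p$ has an exponent outside $Z$. Only the first kind can occur in the expansion of $u$.
\end{proof}

\subsection{Quiver Hecke algebras}

Orient $\mathsf I$, and let $R$ be its quiver Hecke algebra over $\CC$ \cite{KL,Rou}. It is generated by idempotents $e(\nu)$ indexed by sequences of colours, by dots $y_s$, and by crossings of neighbouring strands. It acts faithfully on $\bigoplus_\nu\CC[y]e(\nu)$, as follows. A crossing of equal colours acts as a Demazure operator. A crossing of different colours permutes the two variables. It also multiplies by their difference exactly when the colours are joined by an arrow whose head is the colour of the strand that moves towards the top of the word.

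For \emph{any} choice of reduced expressions of the permutations $w$, the corresponding elements $\tau_we(\nu)$ form a basis of $Re(\nu)$ over $\CC[y]$, on either side. The completion of $R$ in the dots acts faithfully on power series, and it acts on every finite-dimensional graded module $M$.

A \emph{configuration} on a positive word is a finitely supported family $a=(a_k)$ in $\NN$. We view it as a block of $a_k$ strands at each letter $k$. Let $\nu(a)$ be its sequence of colours. Put
\[
M_a=\{\xi\in e(\nu(a))M\mid\text{every crossing inside a block kills }\xi\}=\tau_a\,e(\nu(a))M,
\]
where $\tau_a$ is the product of the longest elements of the blocks. This space is the image of the divided power idempotent of $a$. For a chamber $v$ with top letter $k$ and bottom letter $k'$, put $\partial e_v=e_{k'}-e_k$. Adding $\partial e_v$ to a configuration moves one strand down through $v$.

\begin{theorem}\label{thm:cell}
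Consider a finite positive word which is reduced in the Weyl group of the Kac--Moody algebra of $\mathsf I$, and let $S$ be its set of bounded chambers. For every $p\in\ZZ^S$ there are a simple graded $R$-module $M$ and a configuration $a^\circ$ such that
\[
p=-\sum_ka^\circ_k\lambda_k\big|_S,\qquad\dim M_{a^\circ+\partial n}=c_n(p)|_{t=1}\quad(n\in\ZZ^S).
\]
Here $c_n(p)=0$ unless $n\ge0$, and $M_a=0$ unless $a\geq0$.
\end{theorem}

\begin{proof}
This combines four known theorems about the unipotent cell $N^w$ of the word.

(a) The simple graded $R$-modules give the dual canonical basis \cite{VV11,Rou}. The function attached to $M$ takes the value $\sum_a\dim M_a\prod_k u_k^{a_k}$ on the product of the one-parameter subgroups of the word, with parameters $u_k$.

(b) The dual canonical basis of $\CC[N^w]$ consists of the non-zero restrictions of these functions, multiplied by Laurent monomials in the frozen minors. It is permuted by the twist automorphism \cite[Theorem 6.1]{KO}.

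(c) The Chamber Ansatz \cite{GLS} states that $u_k=X^{-\lambda_k}$. Here the $X_v$ are the images of the initial cluster variables under the inverse twist, and the unbounded chambers at one end of the word are given the value $1$.

(d) The dual canonical basis of the quantum unipotent cell is, up to powers of the quantum parameter, its common triangular basis \cite{Q20}.

Reversing the word replaces $B$ by $-B$ and preserves the set of polynomials in (a). So we may read the word in the direction for which the exchange matrix in (d) is $B$. It follows that $\sL_p^S|_{t=1}$ is a Laurent monomial in the frozen variables times
\[
\sum_a\dim M_a\,X^{-\sum_ka_k\lambda_k}
\]
for some simple $M$. The map $a\mapsto-\sum a_k\lambda_k$ is injective, and by (W1) it sends $\partial n$ to $Bn$. Take for $a^\circ$ the configuration of the leading term.
\end{proof}

\section{The $(q,t)$-characters of simple modules}\label{s:qt}

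\begin{definition}\label{def:qt}
For $g\in\ZZ^{(V)}$, the \emph{$(q,t)$-character} of $L(g)$ is the series $\sL_g$ of the basic word:
\[
\cqt(g)=\sum_{n\in\NN^{(V)}}c_n(g)\,\Psi^{g+Bn}\in\That.
\]
\end{definition}

By (T1) it is bar-invariant, with coefficients in $\NN[t^{\pm1/2}]$.

\begin{theorem}\label{thm:A}
For every $g\in\ZZ^{(V)}$ we have $\cqt(g)|_{t=1}=\chi_q(L(g))$.
\end{theorem}

Fix $g$ and a finite segment of the basic word which contains every colour. Let $S$ be the set of chambers bounded by two letters of the segment. Let $T$ be the set of chambers which contain its upper end; there is one of each colour. We shall prove the following statement.

\begin{proposition}\label{prop:window}
There is $g'\in\ZZ^{(V)}$ with $g'|_S=g|_S$ such that all $\ell$-weights of $L(g')$ have the form $\Psi^{g'+Bn}$ with $n\in\NN^{(V)}$. For $n\in\NN^S$, the multiplicity of $\Psi^{g'+Bn}$ is $c_n(g)|_{t=1}$.
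\end{proposition}

Theorem \ref{thm:A} follows at once. Given $n\in\NN^{(I\times\CC^*)}$, choose the segment so that $S$ contains every vertex $(i,r)\in V$ with $n_{i,q^r}\neq0$. By Lemma \ref{lem:local}, $A^{-n}$ has the same multiplicity in $L(g)$ as in $L(g')$.

\subsection{Framing}

For each $v\in S$, add to the graph of colours a new vertex, joined only to the colour of $v$. Insert one positive letter of this new colour inside the chamber $v$. Call the new letters \emph{red} and the old ones \emph{black}. We fix an orientation of the Dynkin diagram of $\g$, lift it to the black colours, and orient each new edge from red to black.

\begin{lemma}
The framed segment is a reduced word. Its bounded chambers are the elements of $S$, and the quiver on $S$ is unchanged.
\end{lemma}

\begin{proof}
Let $\imath_1,\imath_2,\dots$ be its colours. We check that each root $s_{\imath_1}\cdots s_{\imath_{k-1}}\alpha_{\imath_k}$ has a positive coefficient. If $\imath_k$ has not occurred before, the coefficient of $\alpha_{\imath_k}$ is $1$. Otherwise let $v$ be the chamber just above the $k$-th letter, and apply the reflections from right to left. When we reach the red letter of $v$, the coefficient of $\alpha_{\imath_k}$ is still $1$. So the coefficient of the red root $\alpha_v$ becomes $1$, and it never changes again. Hence the word is reduced.

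Each red colour occurs once, so the red chambers are unbounded. The last assertion follows from (W1).
\end{proof}

Apply Theorem \ref{thm:cell} to the framed segment and $p=g|_S$. We obtain a simple module $M$ and a configuration $a^\circ$. From now on we consider all configurations of the strands of $M$ on the whole bi-infinite framed word. The red strands cannot move. A configuration is \emph{low} if it has no strand above the segment. Put
\[
\mathbf M=\bigoplus_{a\text{ low}}M_a.
\]

\subsection{Difference operators}

Choose $K$ such that the $K$-th power of every dot is zero on $M$. Give a black strand $s$ at the letter $(j,r)$ the coordinate $w_s=q^re^{y_s}$. Give a red strand $u$ of the chamber $(i,r)$ the coordinate $w_u=q^re^{y_u}$. Put $w_s^{1/2}=q^{r/2}e^{y_s/2}$. Define
\begin{gather*}
Z_i(z)=\prod_{(i,r)\in T}\langle q^r\rangle^K\prod_{\substack{u\text{ red, of a}\\ \text{chamber }(i,\cdot)}}\langle w_u\rangle,\qquad
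F_{ij}(z)=\prod_{\substack{u\text{ black}\\ \text{of type }j}}\ \prod_{p\in E_{ji}}\langle q^pw_u\rangle\quad(c_{ij}<0),\\
C_i^+(z)=-\frac{Z_i(z)}{(q_i-q_i^{-1})^2}\prod_{j\to i}F_{ij}(z),\qquad C^-_i(z)=\prod_{j\leftarrow i}F_{ij}(z).
\end{gather*}
Label the strands, and take one copy of the fraction field of $\CC[[y]]$ for each placement of them. For a black strand $s$ of type $i$, let $D_s$ move $s$ up to the previous letter of its colour, keeping the variables $y$. Thus $D_sw_s=q_i^{-2}w_sD_s$. With $s$ and $u$ running over the black strands of type $i$, put
\begin{align}
\phi_i(z)&=\frac{Z_i(z)\prod_{j:\,c_{ij}<0}F_{ij}(z)}{\prod_s\langle q_iw_s\rangle\langle q_i^{-1}w_s\rangle},\label{eq:phi}\\
x^\pm_{i,m}&=\sum_s\,(q_i^{\mp1}w_s)^m\,\frac{\prod_uw_u^{1/2}}{\prod_{u\ne s}(1-w_u/w_s)}\;C_i^\pm\!\big(q_i^{\pm1}/w_s\big)\,D_s^{\pm1}.\label{eq:x}
\end{align}
Let $\phi_i^\pm(z)$ be the expansions of $\phi_i(z)$ at $0$ and at $\infty$. These are the operators of \cite{GKLO,FT}, in our normalization.

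\begin{lemma}\label{lem:GKLO}
The operators \eqref{eq:phi} and \eqref{eq:x} satisfy \eqref{R1} and \eqref{R2}.
\end{lemma}

\begin{proof}
For a strand $s$ of type $j$, replacing $w_s$ by $q_j^2w_s$ multiplies $\phi_i(z)$ by $A^{(i)}_{j,q_jw_s}(z)$. This gives \eqref{R1}.

For \eqref{R2}, consider the term of $x^+_{i,m}$ indexed by $s$ and the term of $x^-_{j,n}$ indexed by $u\ne s$. We claim that they commute. If $i=j$, this is the identity
\[
q_i\,(1-w_u/w_s)(1-q_i^{-2}w_s/w_u)=q_i^{-1}(1-w_s/w_u)(1-q_i^2w_u/w_s).
\]
If $j\to i$, it is the identity $A^{(i)}_{j,b}(1/a)\,A^{(j)}_{i,a}(1/b)=1$, with $a=q_i^{-1}w_s$ and $b=q_jw_u$. In the other cases, neither term involves the variable shifted by the other.

For $u=s$, the contributions of $x^+_{i,m}x^-_{i,n}$ and of $-x^-_{i,n}x^+_{i,m}$ are
\[
\frac{a^{m+n}}{q_i-q_i^{-1}}\,\lim_{z\to1/a}(1-az)\phi_i(z),
\]
with $a=q_i^{-1}w_s$ and $a=q_iw_s$ respectively. By partial fractions, their sum over $s$ is the right-hand side of \eqref{R2}.
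\end{proof}

Let $P_a$ be the ring of power series in the dots which are symmetric in each block of $a$. The operators commute with relabelling the strands, and we now compute them on $\bigoplus_aP_a$.

Suppose that $a$ is obtained from $b$ by moving one strand up through the chamber $v=(i,r)$. Let $y$ be the dot on this strand. Let $\sigma^+\in e(\nu(a))Re(\nu(b))$ take the top strand of the lower block across all strands lying inside $v$, to the bottom of the upper block. Let $\sigma^-$ be the reverse diagram. These diagrams only cross strands of different colours. Let $\pi_a$ take the moving strand across the rest of its block in $a$. On series symmetric in the other strands, $\pi_a$ acts by $\pm\sum_s\prod_{u\neq s}(y_s-y_u)^{-1}$ times the exchange of $y$ and $y_s$, with $s,u$ in that block. Define $\pi_b$ in the same way.

In \eqref{eq:x}, the factor $1-w_u/w_s$ is invertible unless $u$ is in the receiving block, and then it is $y_s-y_u$ times a unit. The argument of $C_i^\pm$ is $z=q^{-r}e^{-y}$. By \eqref{eq:N}, a factor of $C^\pm_i$ attached to a strand $u$ is invertible unless $u$ lies inside $v$ and has a colour adjacent to that of $v$. In that case it is $y-y_u$ times a unit. With our orientation, these are exactly the linear factors contributed by $\sigma^\pm$. Therefore the components between $P_b$ and $P_a$ are
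\begin{equation}\label{eq:local}
x^+_{i,m}=q^{rm}\,\pi_a\,e^{my}f^+\sigma^+,\qquad x^-_{i,m}=q^{rm}\,\pi_b\,e^{my}f^-\sigma^-.
\end{equation}
Here $f^\pm$ are power series, independent of $m$ and symmetric in the stationary strands of each block. They are invertible, except that $f^+$ is divisible by $y^K$ when $v\in T$.

So all components of our operators lie in the completion of $R$. The polynomial representation is faithful, so the relations of Lemma \ref{lem:GKLO} hold there, and hence on $\bigoplus_aM_a$. By the choice of $K$, no strand can be raised through a chamber of $T$. Thus $\mathbf M$ is stable under all the operators.

The dots are nilpotent on $M$. So by \eqref{eq:phi} and \eqref{eq:N}, the subspace $M_{a^\circ+\partial n}$ has $\ell$-weight $\Psi^{g'+Bn}$, where
\[
g'=K\sum_{v\in T}e_v+\sum_{v\in S}a^\circ_ve_v-\sum_{k\text{ black}}a_k^\circ\lambda_k.
\]
In this formula $a_v^\circ$ is the number of red strands of $v$, and $\lambda_k$ is taken in the basic word. By Theorem \ref{thm:cell} we have $g'|_S=g|_S$.

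\subsection{Simplicity}

We use two facts about a module over the nil-Hecke algebra of a block. They hold because such a module is $\CC[y]\otimes_{\mathrm{Sym}}(-)$ applied to its subspace of vectors killed by all crossings. Let $M'_a$ be the subspace of $e(\nu(a))M$ killed by the crossings inside blocks which do not involve the moving strand. Then
\[
M'_a=\sum_{j\geq0}y^jM_a,\qquad\text{and if $\xi\in M_a'$ and $\pi_ay^j\xi=0$ for all $j$, then $\xi=0$.}
\]
The $e^{my}$ span the polynomials in the nilpotent operator $y$. Also $\sigma^\pm$ commute with the dots and with the crossings among stationary strands of a block. So for $v\notin T$, formula \eqref{eq:local} gives:
\begin{itemize}
\item[(i)] a vector of $M_b$ killed by all the components $x^+_{i,m}:M_b\to M_a$ is killed by $\sigma^+$;
\item[(ii)] the images of the components $x^-_{i,m}:M_a\to M_b$ span $\tau_b\,\sigma^-e(\nu(a))M$.
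\end{itemize}
Write $b\le a$ if $b=a+\partial n$ with $n\in\NN^{(V)}$. A colour-preserving permutation from $\nu(a)$ to $\nu(b)$ gives each strand an initial and a final letter. So it makes sense to say that it raises or lowers a strand.

\begin{lemma}\label{lem:sing}
Let $a$ be low, and let $\xi\in M_a$ be non-zero and killed by all $x^+_{i,m}$. Then $b\leq a$ for every low $b$ with $M_b\ne0$.
\end{lemma}

\begin{proof}
Since $M$ is simple, $e(\nu(b))M=\sum_w\CC[y]\tau_w\xi$, summed over the permutations $w$ from $\nu(a)$ to $\nu(b)$. We are free to choose the reduced expressions.

Suppose that $w$ raises some strand, and let $s$ be the topmost raised strand of $\nu(a)$. No strand above $s$ is raised. If $s$ is not the top strand of its block, it therefore crosses the strand just above it. Otherwise, it crosses all strands lying inside the chamber just above its block. This chamber is not in $T$, because $b$ is low.

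So $w$ has a reduced expression which begins with a crossing inside a block, or with $\sigma^+$. For this choice $\tau_w\xi=0$, by (i) in the second case. As $M_b\neq0$, some $w$ raises no strand, and then $b\le a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
A low configuration $a\ge a^\circ$ lies in the segment. By Theorem \ref{thm:cell}, $M_a=0$ unless $a=a^\circ$, and $\dim M_{a^\circ}=1$. So $M_{a^\circ}$ is killed by all $x^+_{i,m}$. By Lemma \ref{lem:sing}, $a^\circ$ is the greatest configuration occurring in $\mathbf M$, and $M_{a^\circ}$ contains every vector killed by all $x^+_{i,m}$.

Next let $b<a^\circ$. We have $M_b=\sum_w\tau_b\tau_w\CC[y]M_{a^\circ}$, summed over the permutations from $\nu(a^\circ)$ to $\nu(b)$. Each of them lowers some strand. Consider the topmost lowered strand of $\nu(b)$. As in Lemma \ref{lem:sing}, $w$ has a reduced expression which ends with a crossing inside a block, or with a diagram $\sigma^-$ coming from a low configuration $a>b$. In the first case $\tau_b\tau_w=0$. In the second case the term lies in the span of the images of the $x^-_{i,m}$, by (ii). By induction, $M_{a^\circ}$ generates $\mathbf M$ under the $x^-_{i,m}$.

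Lemma \ref{lem:recognition} now gives $\mathbf M\simeq L(g')$. For $n\in\NN^S$, the $\ell$-weight space of $\Psi^{g'+Bn}$ is $M_{a^\circ+\partial n}$. It has dimension $c_n(g)|_{t=1}$ by Theorem \ref{thm:cell}.
\end{proof}

\section{The quantum Grothendieck ring for $\Osh$}\label{s:ring}

\subsection{The cluster algebra $\Aw$}

Fix a reduced expression $w_0=s_{j_1}\cdots s_{j_N}$ in the Weyl group of $\g$, and put $w_l=s_{j_1}\cdots s_{j_l}$. Replace each $j_l$ by a \emph{group} of $d_{j_l}$ negative letters, one of each colour of type $j_l$. A \emph{shuffle} is a signed word obtained by inserting these $N$ groups, in order, into the basic word. We label its chambers by $V$, in such a way that those above all negative letters keep their labels.

By (W2), all shuffles are mutation equivalent. They define the cluster algebra $\Aw$. Indeed, the operation at $(j,r)$ in \cite[Section 3]{GHL1} and \cite[Section 3.1]{GHL2} inserts a negative letter at the top of each of the chambers $(j,r),(j,r-2),\dots,(j,r-2d_j+2)$.

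For $v\in V$ and $0\le l\le N$, consider a point of $v$ which lies below the first $l$ groups and above the others. Let $x_{v,l}$ be the cluster variable, of the colour of $v$, at that point. It does not depend on the shuffle. We have $x_{v,l}=x_{v,l-1}$ unless $v$ has type $j_l$. In that case, let $k$ be the bottom letter of $v$ and $v'=k^\downarrow$. The exchange relation in (W2) is the $QQ$-relation
\begin{equation}\label{eq:QQ}
\frac{x_{v,l}}{x_{v,l-1}}=\frac{x_{v',l}}{x_{v',l-1}}+\frac{\prod_{u\in N(k)}x_{u,l-1}}{x_{v,l-1}\,x_{v',l-1}}.
\end{equation}

Let $\Sigma^{(m)}$ be the shuffle with all negative letters placed just below the letters $(j,r)$ with $r\geq-2dm$. Let $B^{(m)}$ be its exchange matrix. Any given finite set of vertices is untouched by the mutations from $\Sigma^{(m)}$ to $\Sigma^{(m+1)}$ once $m$ is large.

\begin{lemma}\label{lem:tri}
Let $p\in\ZZ^{(V)}$. For $m\gg0$, the equations $B^{(m)}n=p$ and $Bn=p$ have the same solutions $n\in\ZZ^{(V)}$.
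\end{lemma}

\begin{proof}
Let $n\ne0$ solve one of them, and let $k'$ be the lowest bottom letter of a chamber in $\supp n$. By (W3), $k'^\downarrow\in\supp p$. So $n$ is supported above a level which depends only on $p$. For $m\gg0$ the columns of $B^{(m)}$ and $B$ agree above this level.
\end{proof}

\subsection{Stabilized $g$-vectors and quantization}

Chari's braid group action on $\ZZ^{(V)}$ \cite{Cha,FH} is defined as follows. If $v$ has type $j$ and bottom letter $k$, then $\Theta_je_v=e_v-\lambda_k$. Otherwise $\Theta_je_v=e_v$. Put $\Theta_{w_l}=\Theta_{j_1}\cdots\Theta_{j_l}$. We use two standard properties. First, $\Theta_j$ preserves $B\ZZ^{(V)}$ and induces the reflection $s_j$ under the map $Be_{(i,r)}\mapsto\alpha_i$. Second,
\begin{equation}\label{eq:w0}
\Theta_{w_0}e_{(i,r)}=-e_{(i^*,\,r-dh^\vee)},
\end{equation}
where $h^\vee$ is the dual Coxeter number and $\alpha_{i^*}=-w_0\alpha_i$.

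For a letter $k$ of type $j_l$, put $\gamma_k=-\Theta_{w_{l-1}}\lambda_k$. Write $|n|=\sum_vn_v$. If $k'$ is the next letter of the same colour below $k$, then (W1) and the first property give
\begin{equation}\label{eq:height}
\gamma_{k'}=\gamma_k+Bc,\qquad|c|=\operatorname{ht}(w_{l-1}\alpha_{j_l})>0.
\end{equation}

The next lemma is due to Geiss--Hernandez--Leclerc \cite{GHL1,GHL2}. We include a short proof in our notation.

\begin{lemma}\label{lem:stable}
For $m\gg0$, the degree of $x_{v,l}$ in the seed $\Sigma^{(m)}$ is $\Theta_{w_l}e_v$.
\end{lemma}

\begin{proof}
By translation, it suffices to prove the formula in $\Sigma^{(0)}$ for all sufficiently high $v$. We use induction on $l$, the case $l=0$ being clear.

The three terms of \eqref{eq:QQ} are pointed series. So the two degrees on the right are comparable and distinct, and the degree on the left is the greater one. For high $v$, the last term has degree $\gamma_k$ by induction.

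Suppose that, for one colour, the first term on the right had the greater degree for all high $v$. Then this degree would be a constant $p$, and we would have $\gamma_k=p+B^{(0)}n_k$ with $n_k\ge0$ for all high $k$. By \eqref{eq:height}, $|n_k|$ would decrease strictly as $k$ goes up, which is absurd. So the left-hand side has degree $\gamma_k$ for some high $v$. By \eqref{eq:height} again, the same holds for all higher $v$ of this colour. Thus $x_{v,l}$ has degree $\Theta_{w_{l-1}}(e_v-\lambda_k)=\Theta_{w_l}e_v$.
\end{proof}

For a shuffle $\Sigma$, let $G_\Sigma$ be the matrix whose columns are the stabilized degrees of its variables. Following \cite{P1}, put
\[
\Lambda_\Sigma(p,p')=\Lambda(G_\Sigma p,G_\Sigma p').
\]

\begin{proposition}
Each pair $(B_\Sigma,\Lambda_\Sigma)$ satisfies \eqref{eq:compat}, and these pairs are related by mutation.
\end{proposition}

\begin{proof}
Let $G$ and $C$ be the $g$-vector and $c$-vector matrices of $\Sigma$ with respect to $\Sigma^{(m)}$. Then $GB_\Sigma=B^{(m)}C$ by \cite[(6.14)]{FZ}, and $C^TG=\mathrm{Id}$ by \cite{NZ}. Fix $u$ and $v$. For $m\gg0$, Lemmas \ref{lem:stable} and \ref{lem:tri} give $G_\Sigma B_\Sigma e_v=BCe_v$ and $G_\Sigma e_u=Ge_u$. Hence
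\[
\Lambda_\Sigma(B_\Sigma e_v,e_u)=2\,Ce_v\cdot Ge_u=2\delta_{uv}.
\]
In an exchange relation, the product of the two exchanged variables has the degree of one of the two monomials. So $\Lambda_\Sigma$ changes by the mutation rule of \cite{BZ}.
\end{proof}

\begin{definition}
Let $\At$ and $\Aup$ be the quantum cluster algebra and the upper quantum cluster algebra of these seeds.
\end{definition}

In simply-laced types, $\At$ is the algebra of \cite{P1}. We keep the notation $x_{v,l}$ for the quantum cluster variables. On any fixed finite set of vertices, the form of $\Sigma^{(m)}$ agrees with $\Lambda$ for $m\gg0$.

\subsection{The canonical basis}

\begin{theorem}\label{thm:B}
There is an injective morphism of algebras $\iota:\Aup\to\That$, with $\iota(x_{v,0})=\Psi_v$, whose image has the $\ZZ[t^{\pm1/2}]$-basis
\[
\{\cqt(g)\mid g\in\ZZ^{(V)}\}.
\]
The structure constants of this basis lie in $\NN[t^{\pm1/2}]$. Every quantum cluster monomial is sent to $\cqt(g)$, where $g$ is its stabilized $g$-vector.
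\end{theorem}

\begin{proof}
By Proposition \ref{prop:infinite}, $\Aup$ has a basis $\mathbf L$ which does not depend on the shuffle. It contains the quantum cluster monomials and has positive structure constants.

\emph{Degrees stabilize.} Let $\sL\in\mathbf L$ have degree $p_m$ in $\Sigma^{(m)}$. There is a cluster monomial $X^a$ of $\Sigma^{(0)}$ such that $X^a*\sL$ is a linear combination of finitely many cluster monomials $X^b$ of $\Sigma^{(0)}$. These are distinct elements of $\mathbf L$, so they have distinct degrees in $\Sigma^{(m)}$. Hence $p_m+\deg X^a$ is the degree of one of the $X^b$. By Lemma \ref{lem:stable}, $p_m$ takes only finitely many values. For large $m$, the mutations therefore avoid its support, and $p_m$ is constant by (T2). Distinct elements of $\mathbf L$ have distinct stabilized degrees.

\emph{Every degree occurs.} By Lemma \ref{lem:stable} and \eqref{eq:w0}, all the vectors $\pm e_v$ are stabilized degrees of cluster variables. So for any $g\in\ZZ^{(V)}$, some product of cluster variables is pointed of degree $g$ in $\Sigma^{(m)}$ for $m\gg0$, up to a power of $t$. Its expansion in $\mathbf L$ contains an element of degree $g$ in $\Sigma^{(m)}$. By (T2), this element has stabilized degree $g$. Call it $\sL(g)$. Thus $\mathbf L=\{\sL(g)\mid g\in\ZZ^{(V)}\}$, and we define $\iota$ by linearity from $\iota(\sL(g))=\cqt(g)$. It is injective, since these series are pointed with distinct degrees.

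\emph{The map $\iota$ is multiplicative.} Fix $g$ and $p$, and take $m\gg0$. By Lemma \ref{lem:tri}, $X^p$ can occur in the expansion of $\sL(g)$ in $\Sigma^{(m)}$ only if $p=g+Bn$ with $n\ge0$. The quivers of $\Sigma^{(m)}$ and of the basic word agree on $\supp n$. By (T1) and (T4), the coefficient is then $c_n(g)$. Hence, for every $u\in\Aup$, the coefficient of $X^p$ in $u$ equals that of $\Psi^p$ in $\iota(u)$ when $m\gg0$.

Apply this to $u=\sL(g)*\sL(g')$. By Lemma \ref{lem:tri}, the coefficient of $X^p$ vanishes unless $p=g+g'+Bn$. In that case it equals
\[
\sum_{n'+n''=n}t^{\Lambda(g+Bn',\,g'+Bn'')/2}\,c_{n'}(g)\,c_{n''}(g').
\]
This is the coefficient of $\Psi^p$ in $\cqt(g)*\cqt(g')$.

Finally, $x_{v,0}=\sL(e_v)$, and $\cqt(e_v)=\Psi_v$ by (T3).
\end{proof}

By Theorems \ref{thm:A} and \ref{thm:B}, the specialization of $\Aup$ at $t^{1/2}=1$ is the ring $\bigoplus_g\ZZ[L(g)]$. After adjoining the constant $\ell$-weights, this is the Grothendieck ring of the finite length objects of $\Osh$. In particular, a product of simple classes is a finite sum of simple classes, as shown by Hernandez and Zhang \cite{HZ}.

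Write $g=g^+-g^-$ with $g^\pm\geq0$ of disjoint supports, and define the \emph{standard character}
\[
E_t(g)=t^{\Lambda(g^+,g^-)/2}\,\Psi^{g^+}*\cqt(-g^-).
\]
Any finite set of variables $x_{v,N}$ lies in a single cluster. So $\cqt(-g^-)$ is a normalized product of the series $\cqt(-e_v)$, which are the images of these variables by \eqref{eq:w0}. Thus $E_t(g)\in\iota(\At)$, and it deforms the class of a product of prefundamental representations.

\begin{corollary}\label{cor:KL}
There is a finite expansion
\[
E_t(g)=\cqt(g)+\sum_{g'\prec g}P_{g,g'}(t)\,\cqt(g'),\qquad P_{g,g'}\in t^{-1/2}\NN[t^{-1/2}],
\]
and $P_{g,g'}(1)$ is the multiplicity of $L(g')$ in that product. The series $\cqt(g)$ is the unique bar-invariant element of
\[
E_t(g)+\sum_{g'\prec g}t^{-1/2}\ZZ[t^{-1/2}]\,E_t(g'),
\]
where infinite sums are allowed.
\end{corollary}

\begin{proof}
The expansion is (T3) in $\Sigma^{(m)}$ for $m\gg0$, and the value at $t=1$ comes from Theorem \ref{thm:A}. Since intervals for $\preceq$ are finite, the expansion can be inverted. For uniqueness, the difference of two solutions would have a maximal term whose coefficient is bar-invariant and lies in $t^{-1/2}\ZZ[t^{-1/2}]$.
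\end{proof}

In particular, each $\cqt(g)$ is a convergent sum of elements of $\iota(\At)$.

\begin{example}
In type $A_1$, write $V=2\ZZ$. Then
\[
\cqt(-e_r)=\sum_{k\ge0}\Psi^{e_{r+2}-e_{r-2k+2}-e_{r-2k}}.
\]
In $E_t(e_{r-2}-e_r)$, the terms with $k\geq2$ acquire a factor $t^{-1}$. This gives
\[
E_t(e_{r-2}-e_r)=\cqt(e_{r-2}-e_r)+t^{-1}\cqt(e_{r+2}-e_{r-4}).
\]
The first constituent is two-dimensional and the second is infinite-dimensional.\hfill$\diamondsuit$
\end{example}

\section{Application 1: the monoidal categorification conjecture}\label{s:GHL}

Geiss, Hernandez and Leclerc define a ring morphism $I:\Aw\to K_0(\Osh)$, see \cite[Theorems 7.4 and 9.15]{GHL1} and \cite{GHL2}. For $v=(i,r)$, the $q$-character of $I(x_{v,l})$ is the normalized $Q$-variable $\underline Q_{w_l(\varpi_i^\vee),q^r}$ of \cite{FH}. We only use that this series is pointed of degree $\Theta_{w_l}e_v$, and that it equals $\Psi_v$ for $l=0$.

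\begin{theorem}\label{thm:GHL}
Let $\g$ be of any finite type. For every cluster monomial $x$ of $\Aw$, we have $I(x)=[L(g)]$, where $g$ is the stabilized $g$-vector of $x$.
\end{theorem}

\begin{proof}
By Theorems \ref{thm:A} and \ref{thm:B}, it suffices to show that $\chi_q\circ I$ agrees with the specialization of $\iota$ at $t=1$. This is essentially the limit theorem of \cite{GHL2}, and we give a direct argument. By the Laurent phenomenon, it is enough to compare the two maps on the $x_{v,l}$. They agree for $l=0$, and we use induction on $l$.

Fix a colour of type $j_l$. For $v$ of this colour, with bottom letter $k$, both images of $x_{v,l}/x_{v,l-1}$ are pointed of degree $\gamma_k$. By \eqref{eq:QQ} and induction, their difference does not depend on $v$. If it had an exponent $p$, then $p=\gamma_k+Bn_k$ with $n_k\geq0$ for every letter $k$ of this colour. By \eqref{eq:height}, $|n_k|$ decreases strictly as $k$ goes down. This is impossible, so the difference is zero.
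\end{proof}

This proves \cite[Conjecture 9.16]{GHL1} and its extension to all types in \cite{GHL2}. We can also compare the two rings. In simply-laced types the following statement is due to \cite{KLLPW}.

\begin{corollary}\label{cor:span}
In every type, $\QQ\otimes I(\Aw)=\bigoplus_g\QQ\,[L(g)]$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:B}, the span of the $[L(g)]$ lies between $\Aw$ and its upper cluster algebra. In simply-laced types, Francone and Leclerc \cite{FL} proved that these two algebras agree over $\CC$.

In general, the basic word is a concatenation of reduced words for the longest element of the unfolded Weyl group \cite{FO}. The negative letters also form such a reduced word. Place them between two of the pieces. Braid moves are mutations or relabellings \cite{SW}. So finitely many mutations inside each piece transform our shuffle into a shuffle of the unfolded simply-laced type.

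The mutations belonging to different pieces commute. Any given element, and any finite sequence of mutations, is affected by only finitely many pieces. Hence the two shuffles have the same cluster algebra and the same upper cluster algebra, and \cite{FL} applies. The equality over $\CC$ implies the equality over $\QQ$.
\end{proof}

\section{Application 2: Hernandez's conjecture}\label{s:Her}

For a letter $k=(i,r)$ of the basic word, put $Y_k=e_{k^\downarrow}-e_{k^\uparrow}$. Then $\Psi^{Y_k}$ is the usual variable $Y_{i,q^r}$. The $\Psi^{\pm Y_k}$ generate Hernandez's quantum torus. Call an exponent \emph{dominant} if it lies in $\sum_k\NN Y_k$. A module $L(m)$ with $m\in\sum_k\ZZ Y_k$ is a module over the quantum loop algebra, and it is finite-dimensional exactly when $m$ is dominant.

We recall the definitions of \cite{H04}, in the form used in \cite{FHOO1}. Let $\mathcal K_{i,t}$ be the algebra generated by the elements $\Psi^{Y_k}+\Psi^{Y_k+Be_{k^\uparrow}}$ for $k$ of type $i$, and $\Psi^{\pm Y_k}$ for $k$ of other types. There is a unique Laurent polynomial $F_t(Y_k)\in\bigcap_i\mathcal K_{i,t}$ whose only dominant term is $\Psi^{Y_k}$. For $m=Y_{k_1}+\dots+Y_{k_s}$, with the letters ordered from top to bottom, let $M_t(m)$ be the product $F_t(Y_{k_1})*\dots*F_t(Y_{k_s})$, normalized to be pointed. Finally, $L_t(m)$ is the unique bar-invariant element of
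\[
M_t(m)+\sum_{m'\prec m\text{ dominant}}t^{-1}\ZZ[t^{-1}]\,M_t(m').
\]

\begin{theorem}\label{thm:Her}
Let $\g$ be of any finite type, and let $m$ be dominant. Then $L_t(m)=\cqt(m)$. In particular,
\[
L_t(m)|_{t=1}=\chi_q(L(m)).
\]
\end{theorem}

The first equality can also be deduced from \cite{Q17,FHOO1,FHOO2}. The second is Hernandez's conjecture.

\begin{proof}
We first show that $F_t(Y_k)=\cqt(Y_k)$. Let $v$ be a chamber of type $i$. Each generator of $\mathcal K_{i,t}$ either has no negative power of $\Psi_v$, or is the variable obtained by mutation at $v$ times a monomial free of $\Psi_v$. So $F_t(Y_k)$ is a Laurent polynomial in every cluster adjacent to that of the basic word. By \cite[Theorem 5.1]{BZ} and Proposition \ref{prop:infinite}, it is a finite combination of series $\cqt(g)$ which are Laurent polynomials.

These $g$ lie in the span of the $Y$'s, and $L(g)$ is finite-dimensional by Theorem \ref{thm:A}. So they are dominant. By Theorem \ref{thm:A}, positivity and \cite{FM}, the only dominant term of $\cqt(Y_k)$ is $\Psi^{Y_k}$. Hence $F_t(Y_k)-\cqt(Y_k)$ is a finite combination of series $\cqt(g)$ with $g$ dominant, and it has no dominant term. Looking at a maximal $g$ shows that it is zero.

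We now prove, by induction on the number of letters of $m$, that
\begin{equation}\label{eq:std}
M_t(m)\in\cqt(m)+\sum_{m'\prec m\text{ dominant}}t^{-1/2}\ZZ[t^{-1/2}]\,\cqt(m').
\end{equation}
Write $m=Y_k+m_1$, where $k$ is the top letter of $m$. Let $V_k$ be the set of chambers whose top letter is $k$ or a lower letter. Suppose that $m'$ involves no letter above $k$, and that $m'+Bn$ is dominant for some $n\ge0$. Then $\supp n\subset V_k$. Indeed, if $v\in\supp n$ has the highest top letter $k_1$, then $Y_{k_1}$ has coefficient $-n_v$ in $Bn$. It follows that $m'+Bn$ involves no letter above $k$ either.

Let $m'=m_1+Bn$ be a dominant exponent occurring in \eqref{eq:std} for $m_1$. By positivity and Theorem \ref{thm:A}, the product $\cqt(Y_k)*\cqt(m')$ is a finite combination of series $\cqt(m'')$ with $m''$ dominant. By the previous paragraph, all of them survive truncation to a large finite set $S\subset V_k$. On $S$ we have $Y_k|_S\geq0$, so $\cqt(Y_k)$ truncates to $\Psi^{Y_k}$. Then (T3) gives
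\[
t^{-\Lambda(Y_k,m')/2}\,\cqt(Y_k)*\cqt(m')\in\cqt(Y_k+m')+\sum_{m''}t^{-1/2}\NN[t^{-1/2}]\,\cqt(m'').
\]
Moreover $\Lambda(Y_k,m')-\Lambda(Y_k,m_1)=-2n_{k^\downarrow}\le0$. This proves \eqref{eq:std} for $m$.

The series $\cqt(m)$ are bar-invariant. So \eqref{eq:std} and the uniqueness argument of Corollary \ref{cor:KL} give $L_t(m)=\cqt(m)$. Theorem \ref{thm:A} concludes the proof.
\end{proof}

\section{Further questions}\label{s:further}

We have not proved that $\At=\Aup$ over $\ZZ[t^{\pm1/2}]$. Corollary \ref{cor:KL} shows that the first algebra is dense in the second, and Corollary \ref{cor:span} gives equality at $t=1$ over $\QQ$. The analogous integral question for quantized coordinate rings of simple groups is studied in \cite{OQY}.

Theorem \ref{thm:GHL} shows that cluster monomials are classes of real simple modules. We do not address the converse. It would also be interesting to compare $\cqt$ with the characters defined in \cite{N26} by means of shuffle algebras. For finite-dimensional modules, Theorem \ref{thm:Her} shows that the two agree at $t=1$.

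\end{document}
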